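\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\sC}{\mathsf C}
\newcommand{\sm}{\mathsf m}
\newcommand{\sT}{\mathsf T}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

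\title{\normalsize\textbf{ON THE UNIVERSALITY OF CABLE-GRAPH PERCOLATION\\ IN DIMENSIONS 3, 4 AND 5}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We consider gradient fields on $\Z^d$, $d=3,4,5$, with an even and uniformly convex potential, and the bond percolation model obtained by reflecting the field around a level. For a quadratic potential this is cable-graph percolation of the Gaussian free field. We prove that the critical behaviour does not depend on the potential. We determine the one-arm probability, the volume tail and the near-critical moments up to constants, and we show that the critical clusters have the same scaling limit as in the Gaussian case. The potential need not be close to quadratic, and no loop soup is available. The proofs rest on a maximum principle for the Langevin dynamics, a three-arm estimate, and an exact cancellation at places where only two large clusters meet.
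\end{abstract}

\section{Introduction}\label{sec:intro}

The sign clusters of the Gaussian free field on the cable system of $\Z^d$, introduced by Lupu \cite{Lup}, are now well understood in dimensions $d=3,4,5$. Their one-arm probability has order $R^{-(d-2)/2}$ \cite{DW,DPR2,CD1}, their volumes are known \cite{CD2,DPR3}, and near-critical exponents were obtained in \cite{DPR1,DPR4}. Recently Cai and Ding \cite{CD4} proved that they have a conformally invariant scaling limit. Rodriguez and Zhang \cite{RZ} followed the one-arm probability along slabs from dimension three down to dimension two; see \cite{Gao,RSZ} for $d\ge6$.

In all these works the graph may vary, but the field is Gaussian, and the proofs use the Brownian loop soup or explicit Gaussian formulas. Much of the interest in the model comes from the belief that it describes a universality class which also contains models without such structure \cite{CDPR}, and \cite{RZ} ends by asking for analogous results for other percolation and spin models. In this article we prove universality, of the exponents and of the scaling limit, for an infinite-dimensional family of non-Gaussian models.

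\medskip

We now define these models. Throughout,
\[
d\in\{3,4,5\},\qquad \alpha=\tfrac{d-2}2,\qquad d_f=d-\alpha=\tfrac{d+2}2 .
\]
We write $|\cdot|$ for the sup-norm, $B(z,r)=\{x\in\Z^d:|x-z|\le r\}$ and $B_r=B(0,r)$. Fix $\Lambda\ge1$. A \emph{potential} is an even function $V\in C^2(\R)$ with $\Lambda^{-1}\le V''\le\Lambda$. For finite $U\subset\Z^d$, consider the field $\phi$ which vanishes off $U$ and has on $\R^U$ a density proportional to
\begin{equation}\label{eq:gibbs}
\exp\Big\{-\sum_{\{x,y\}}V(\phi_x-\phi_y)\Big\},
\end{equation}
the sum being over nearest-neighbour edges meeting $U$. Its law $\P_U$ converges to a translation invariant law $\P=\P^V$ as $U\uparrow\Z^d$; see Proposition~\ref{prop:limit}.

Given $\psi:\Z^d\to\R$, declare each edge $e=\{x,y\}$ to be a \emph{bond}, independently, with probability
\begin{equation}\label{eq:bond}
p_e=\big(1-\exp\{V(\psi_x-\psi_y)-V(\psi_x+\psi_y)\}\big)_+ .
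\end{equation}
The \emph{clusters} of $\psi$ are the components of the resulting graph on $\{\psi\neq0\}$. Since $p_e=0$ unless $\psi_x\psi_y>0$, each cluster is positive or negative. These are the clusters of the reflection algorithm for random surfaces \cite{EHMPS,She,CP}. They play for \eqref{eq:gibbs} the role that Fortuin--Kasteleyn clusters play for the Ising model. If $V(t)=t^2/2$ and $\psi=\phi$, then $p_e=(1-e^{-2\phi_x\phi_y})_+$ and one recovers the sign clusters on the cable system.

For $a\in\R$, let $\cC^a$ be the cluster of the origin for $\psi=\phi-a$ if $\phi_0>a$, and the empty set otherwise. Let
\[
\theta(a,R)=\P\big(\cC^a\not\subset B_R,\ |\cC^a|<\infty\big),\qquad \xi=|a|^{-2/(d-2)}\in(0,\infty].
\]

\begin{theorem}[Critical exponents]\label{thm:exp}
For every potential $V$, all $|a|\le1$ and all $R\ge1$,
\begin{gather}
\P(|\cC^a|=\infty)=\P(|\phi_0|<|a|)\,1_{a<0}\asymp|a|\,1_{a<0},\label{eq:beta}\\
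cR^{-\alpha}e^{-C(R/\xi)^{d-2}}\le\theta(a,R)\le CR^{-\alpha}e^{-c(R/\xi)^{\alpha/8}}.\label{eq:arm}
\end{gather}
In particular $\theta(0,R)\asymp R^{-(d-2)/2}$. For all $x\neq0$ and $n\ge1$,
\begin{equation}\label{eq:vol}
\P(x\in\cC^0)\asymp|x|^{2-d},\qquad \P(|\cC^0|\ge n)\asymp n^{-\frac{d-2}{d+2}}.
\end{equation}
For $0<|a|\le1$ and integers $k\ge1$, with constants depending on $k$,
\begin{equation}\label{eq:mom}
\E\big[|\cC^a|^k;\,|\cC^a|<\infty\big]\asymp\xi^{\,kd_f-\alpha}.
\end{equation}
\end{theorem}

Our main result says that the potential cannot be seen at all in the macroscopic geometry of the critical clusters. Call two families of subsets of $\Z^d$ \emph{$(\epsilon,N)$-close} if there is a bijection from a subfamily of the first to a subfamily of the second with two properties. Matched sets are within Hausdorff distance $\epsilon N$, and every set of either family which meets $B_{N/\epsilon}$ and has diameter at least $\epsilon N$ is matched.

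\begin{theorem}[Universality]\label{thm:univ}
Let $V$ be a potential and $\epsilon\in(0,1)$. For all sufficiently large $N$, the clusters of $\phi$ under $\P^V$ can be coupled with the sign clusters of the cable-system Gaussian free field on $\Z^d$ so that the two families are $(\epsilon,N)$-close with probability at least $1-\epsilon$.
\end{theorem}

For a family $\mathfrak C$ of subsets of $\R^d$, let $\mathfrak C(L,\epsilon)$ consist of its members which lie in $(-L,L)^d$ and have diameter larger than $\epsilon$. The distance between two finite families is the minimum, over bijections, of the largest Hausdorff distance between matched sets. By \cite[Theorem 1.1]{CD4} there is a countable, conformally invariant random family $\mathfrak C_\infty$ such that the Gaussian sign clusters $\mathfrak C_N$, rescaled by $1/N$, satisfy $\mathfrak C_N(L,\epsilon)\to\mathfrak C_\infty(L,\epsilon)$ in law for all $L,\epsilon>0$.

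\begin{corollary}[Scaling limit]\label{cor:limit}
For every potential $V$ and all $L,\epsilon>0$, the clusters $\mathfrak C^V_N$ of $\phi$ under $\P^V$, rescaled by $1/N$, satisfy $\mathfrak C_N^V(L,\epsilon)\to\mathfrak C_\infty(L,\epsilon)$ in law.
\end{corollary}

\begin{proof}
Since $\mathfrak C_\infty$ is countable and dilation invariant, almost surely none of its members has diameter $\epsilon$ or has $\sup|x|=L$. Apply the Gaussian result to $(L+\eta,\epsilon-\eta)$ and to $(L-\eta,\epsilon+\eta)$ and compare cardinalities. It follows that the two corresponding subfamilies of $\mathfrak C_N$ coincide with probability tending to one as $N\to\infty$ and then $\eta\to0$. On this event, a sufficiently accurate matching from Theorem~\ref{thm:univ} restricts to a bijection between $\mathfrak C_N(L,\epsilon)$ and $\mathfrak C^V_N(L,\epsilon)$.
\end{proof}

\begin{remark}
\begin{enumerate}[label=\arabic*)]
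\item In the usual notation, Theorem~\ref{thm:exp} gives $\beta=1$, $\eta=0$, $\nu=\frac2{d-2}$, $\gamma=\frac4{d-2}$ and $\delta=\Delta=\frac{d+2}{d-2}$. The two-point estimate is a quick consequence of known covariance bounds \cite{DD}. To our knowledge the other estimates are new for every non-quadratic $V$. The proofs of the two theorems use no Gaussian percolation result as an input.
\item The \emph{field} $\phi$ is known to rescale to a free field \cite{NS,GOS}. This does not determine connectivity, which depends on individual edges. In the plane, Miller \cite{Mil2} proved universality of the zero contour line for such fields. For the Gaussian field, universality with respect to the underlying graph is discussed in \cite[Remark 1.2]{CD4}.
\end{enumerate}
\end{remark}

The proof of Theorem~\ref{thm:exp} starts from an idea of \cite{CD1}, which is to reveal the negative clusters attached to a set. The remaining field has non-negative boundary values. We run its Langevin dynamics and that of its mirror image with the same noise, as in \cite{FS}, and call $w$ half their difference. If $\rho$ is the modulus of $\phi$ on the revealed clusters, then
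\begin{equation}\label{eq:heur}
w-\rho\ \text{ is the average of two copies of }\phi .
\end{equation}
Moreover, $w$ is a subsolution of a heat equation and vanishes wherever $\rho>0$. If $w$ were much larger than the fluctuations of $\phi$ at some scale, then so would be $\rho$. The support of $\rho$ would then be hard to avoid for a random walk, which forces $w$ to be small. We make this precise by a weighted maximum principle, in the spirit of the Keller--Osserman bound and of \cite{MW}. This is the only place where $d<6$ is needed.

To prove Theorem~\ref{thm:univ} we replace a quadratic potential by $V$ in one cube of side $sN$ at a time. Interpolation through hybrid models was used in three dimensions by Kozma \cite{Koz}, whose work also inspired \cite{CD4}. The difficulty is that about $s^{-\alpha}$ cubes are met by two large clusters, and any of them may be pivotal. We observe that if at most two large clusters meet a cube, then the way they are connected inside it can be recovered, on average, from \emph{signs outside the cube}. By homogenization, the law of the field outside barely feels the replacement. The error therefore comes only from cubes met by three large clusters, and we show that the expected number of such cubes is $O(s^c)$.

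\medskip

The article is organized as follows. Section~\ref{sec:setup} collects the basic tools. Section~\ref{sec:max} contains the maximum principle, from which Theorem~\ref{thm:exp} is deduced in Section~\ref{sec:exp}. Section~\ref{sec:cross} gives crossing and capacity estimates, which lead to the three-arm bound of Section~\ref{sec:three}. Theorem~\ref{thm:univ} is proved in Section~\ref{sec:swap}, up to a homogenization lemma proved in Appendix~\ref{app}.

Constants $c,C\in(0,\infty)$ depend only on $d$ and $\Lambda$ unless indicated, and may vary between occurrences. Numbered constants stay fixed, and $f\asymp g$ means $cg\le f\le Cg$.

\section{Reflections and dynamics}\label{sec:setup}

\subsection{Models and explorations}
We need a class of laws which is stable under exploration of clusters. A \emph{model} consists of a finite domain $U\subset\Z^d$, boundary values $b:U^c\to\R$, and a potential $V_e$ and a weight $\kappa_e\ge1$ for each edge $e$ meeting $U$. We require that $\kappa_e=1$ unless $e$ has an endpoint outside $U$ at which $b$ vanishes. The field equals $b$ off $U$ and has density proportional to $e^{-H}$. Here
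\[
H(\phi)=\sum_{e\cap U\neq\emptyset}\kappa_eV_e(\nabla_e\phi),\qquad\text{and we set}\qquad \|g\|^2=\sum_{e\cap U\neq\emptyset}\kappa_e(\nabla_eg)^2 .
\]
A model is \emph{even} if $b\equiv0$, and \emph{plain} if in addition $\kappa\equiv1$. We keep writing $\P$ for its law when no confusion can arise.

Bonds are placed on the edges meeting $U$, using \eqref{eq:bond} with $V_e$. We realize them with independent uniform variables $\zeta_e$: an edge is a positive bond if both endpoints are positive and $\zeta_e>1-p_e$, and a negative bond if both are negative and $\zeta_e<p_e$. By convexity, $p_e$ increases with the moduli of the endpoints when their signs agree. Hence the presence of a positive bond and the absence of a negative bond are increasing in $(\phi,\zeta)$. Convexity also implies that $(\phi,\zeta)$ satisfies the FKG inequality and is stochastically increasing in $b$.

\begin{lemma}\label{lem:reflect}
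The following hold in every model.
\begin{enumerate}[label=(\roman*)]
\item Given $|\phi|$ and the bonds, the signs of the clusters contained in $U$ are independent and uniform.
\item Let $A\subset\Z^d$, and let $K$ be a random union of clusters. Suppose that for each $K_0$ the event $\{K=K_0\}$ is determined by $\phi|_{A\cup K_0}$ and the states of the edges meeting $K_0$. On an extension of the probability space, there is a $\sigma$-algebra $\cF$ containing these data such that, given $\cF$, the field $\phi1_{K^c}$ and its bonds follow a model with domain $U\setminus(A\cup K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the joint density of field and bonds, an edge $\{x,y\}$ with $\kappa_e=1$ contributes
\[
e^{-V_e(|\phi_x|+|\phi_y|)}\quad\text{or}\quad\big(e^{-V_e(|\phi_x|-|\phi_y|)}-e^{-V_e(|\phi_x|+|\phi_y|)}\big)1_{\phi_x\phi_y>0},
\]
the first if it is not a bond and the second if it is. An edge with $\kappa_e>1$ is never a bond and contributes an even function of its free endpoint. So flipping a cluster preserves the weight, which gives (i).

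For (ii), condition on the stated data. An edge from $y\in K$ to a free vertex with value $t$ contributes $e^{-V_e(u+|t|)}$, where $u=|\phi_y|$. Write $V_e(u+|t|)=V_e'(u)|t|+\widetilde V(t)$; then $\widetilde V$ is a potential. The function $e^{-V_e'(u)|t|}$ is a mixture of the functions $e^{-\tau t^2/2}$, $\tau\ge0$. We add the mixing variables $\tau$ to the space and to $\cF$. The edge then carries $\widetilde V(t)+\tau t^2/2$, which is $1+\tau$ times a potential.
\end{proof}

Since $H-\frac1{2\Lambda}\|\cdot\|^2$ is convex, every function $F$ which is $L$-Lipschitz for $\|\cdot\|$ satisfies
\begin{equation}\label{eq:conc}
\E\, e^{F-\E F}\le e^{\Lambda L^2/2};
\end{equation}
see \cite{Led}. Let $\langle\phi\rangle_Q$ be the average of $\phi$ over a cube $Q$ of side $r$. By the Sobolev inequality it is $Cr^{-\alpha}$-Lipschitz. Thus in every even model
\begin{equation}\label{eq:avg}
\P\big(|\langle\phi\rangle_Q|>ur^{-\alpha}\big)\le2e^{-cu^2},\qquad u>0.
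\end{equation}
We write $\Aff(\mu,\nu)=\int\sqrt{d\mu\,d\nu}$ for the Hellinger affinity. It is jointly concave and increases when passing to marginals.

\begin{lemma}\label{lem:shift}
Let $\phi,\phi'$ follow two models which differ at most in their boundary values $b,b'$, and let $g$ equal $b-b'$ on the outer boundary of $U$. The laws $\mu$ of $\phi|_U$ and $\nu$ of $(\phi'+g)|_U$ satisfy, for all $0\le f\le1$,
\[
\nu(f)^2\le e^{C\|g\|^2}\mu(f),\qquad \Aff(\mu,\nu)\ge e^{-C\|g\|^2},\qquad \TV(\mu,\nu)\le C\|g\|.
\]
\end{lemma}

\begin{proof}
The density $h=d\nu/d\mu$ is proportional to $e^F$ with $F(\phi)=H(\phi)-H(\phi-g)$, and $F$ is $\Lambda\|g\|$-Lipschitz. By \eqref{eq:conc} and Jensen's inequality, $\mu(h^2)\le e^{C\|g\|^2}$. The claims follow from Cauchy--Schwarz, from $1\le\mu(\sqrt h)^2\mu(h^2)$, and from $\TV\le1\wedge(\mu(h^2)-1)^{1/2}$.
\end{proof}

\subsection{Random walks}
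An \emph{environment} is a family of conductances $\omega_t(e)\in[\Lambda^{-1},\Lambda]$ on all edges of $\Z^d$, continuous in $t$. It defines a walk $X$ with generator $\cL_tf(x)=\sum_{y\sim x}\omega_t(x,y)(f(y)-f(x))$. Transposing the kernel of $X$ amounts to reversing time in $\omega$. We use the following estimates, valid in every environment; see \cite[Appendix B]{GOS} and \cite[Section 4]{DD}:
\begin{equation}\label{eq:hk}
\begin{aligned}
P_x(X_t=y)&\le C(1\vee t)^{-d/2}e^{-c|x-y|/(1\vee\sqrt t)},\\
P_x(X_t=y)&\ge ct^{-d/2}\qquad\text{if } t\ge1\vee d|x-y|^2 .
\end{aligned}
\end{equation}
The upper bound and the strong Markov property give
\begin{equation}\label{eq:exit}
P_x\big(\textstyle\sup_{s\le t}|X_s-x|\ge u\sqrt t\big)\le Ce^{-cu},\qquad t\ge1 .
\end{equation}
Let $Z(z,r)=[-r^2,0]\times B(z,r)$. The same references give the De Giorgi--Nash estimate: if $\partial_tw=\cL_tw$ in $Z(z,R)$ and $1\le r\le R$, then
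\begin{equation}\label{eq:holder}
\operatorname{osc}_{Z(z,r)}w\le C(r/R)^c\textstyle\sup_{Z(z,R)}|w| .
\end{equation}

Let $G$, $\capa(D)$ and $e_D$ be the Green's function, capacity and equilibrium measure for unit conductances on $\Z^d$. Let $T_D$ be the entrance time of $X$ in $D$. For $D\subset B(x,r)$ and $r\ge1$,
\begin{equation}\label{eq:hit}
P_x(T_D\le2dr^2)\ge c\,r^{2-d}\capa(D).
\end{equation}
Indeed, by \eqref{eq:hk} the mean of $\int_{dr^2}^{2dr^2}e_D(X_t)\,dt$ is at least $cr^{2-d}\capa(D)$. Since $Ge_D\le1$, it is also at most $CP_x(T_D\le2dr^2)$. If $\capa(D)\ge\eta r^{d-2}$, then by \eqref{eq:exit} we may require in \eqref{eq:hit} that the walk stays in $B(x,C(\eta)r)$ until $T_D$.

\subsection{Langevin dynamics}
Let $(W_x)_{x\in\Z^d}$ be independent two-sided Brownian motions. The \emph{dynamics} of a model is the stationary solution of
\[
d\phi(t,x)=-\partial_xH(\phi(t,\cdot))\,dt+\sqrt2\,dW_x(t),\quad x\in U,\qquad \phi(t,\cdot)=b\ \text{ off }U .
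\]
The drift is Lipschitz and strongly monotone. So this solution exists, is a function of the past increments of $W$, and has the law of the model at each time. All models are driven by the same $W$. Suppose that $x$ lies in the domains of two models whose potentials and weights coincide on the edges at $x$. The difference $w$ of their dynamics then satisfies
\begin{equation}\label{eq:lin}
\partial_tw(t,x)=\sum_{y\sim x}\kappa_{xy}\,\omega_t(x,y)\big(w(t,y)-w(t,x)\big),
\end{equation}
where $\omega_t(e)$ is an average of $V_e''$ between the two gradients. On all other edges we put $\omega=1$.

The next lemma turns a bound on $w$ into a comparison of laws. A coupling with a similar purpose appears in \cite{Mil1} for $d=2$.

\begin{lemma}\label{lem:compare}
Let $r\ge100$, let $S\subset B(z,r)$, and let $S^+$ be the $r/10$-neighbourhood of $S$. Suppose that two models have the same domain within $S^+$, zero boundary values on the rest of $S^+$, and the same potentials and weights on the edges meeting $S^+$. Let $m=r^\alpha\sup_{[-r^2,0]\times S^+}|w|$. Then their marginals $\mu,\nu$ on $S$ satisfy
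\[
\TV(\mu,\nu)\le C\,\E m,\qquad \Aff(\mu,\nu)\ge\exp\{-C\,\E m^2\}.
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the $r/20$-neighbourhood of $S$. Choose $\chi:\Z^d\to[0,1]$ with $|\nabla\chi|\le C/r$ which equals one on the outer boundary of $\Omega$ and vanishes on $S$ and within distance one of $(S^+)^c$. Multiply \eqref{eq:lin} by $\chi^2w$, sum over $x$ and integrate in time. For $e=\{x,y\}$ we have
\[
\nabla_ew\,\nabla_e(\chi^2w)=(\nabla_e(\chi w))^2-w(x)w(y)(\nabla_e\chi)^2 ,
\]
and the last term vanishes if $\kappa_e>1$. We obtain $r^{-2}\int_{-r^2}^0\|\chi w(t,\cdot)\|^2dt\le Cm^2$.

Given their values off $\Omega$, the two fields follow models on $U\cap\Omega$ which differ only in their boundary values. Evaluate these two conditional laws at the boundary values of the two dynamics at time $t$. Lemma~\ref{lem:shift} applies with $g=\chi w(t,\cdot)$, and $g$ vanishes on $S$. Averaging over the dynamics gives $\TV(\mu,\nu)\le C\E\|g\|$ and $\Aff(\mu,\nu)\ge\exp\{-C\E\|g\|^2\}$. It remains to average over $t$.
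\end{proof}

\section{A maximum principle}\label{sec:max}

Fix an even model, a level $a\in[0,1]$ and a set $A\subset\Z^d$. If $a>0$, we assume that the model is plain and that $A\supset U^c$. Then $\psi=\phi-a$ follows a model. Let $K$ be the union of the negative clusters of $\psi$ that meet $A$, and let $\rho=|\psi|1_K$.

By Lemma~\ref{lem:reflect}(ii), given $\cF$ the field $\psi1_{K^c}$ follows a model $\mu_+$ on $U\setminus(A\cup K)$. Its boundary values are non-negative and vanish off $A$. Let $\mu_-$ be the model with the opposite boundary values, which is the image of $\mu_+$ under a global sign change. Let $\psi^\pm$ be their dynamics, with $W$ independent of $\cF$, and set
\begin{equation}\label{eq:w}
w=\tfrac12(\psi^+-\psi^-),\qquad \Xi=w-\rho+a .
\end{equation}
At each time, $\psi^+-\rho$ and $-\psi^--\rho$ both have the law of $\psi$. So $\Xi(t,\cdot)$ is the average of two copies of $\phi$, which is \eqref{eq:heur}.

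By \eqref{eq:lin} and the maximum principle, $w\ge0$. It vanishes on $D=K\cup U^c$. Lowering the weights in \eqref{eq:lin} to one can only increase the right-hand side, so $\partial_tw\le\cL_tw$ off $A\cup D$. Consequently
\begin{equation}\label{eq:FK}
w(t,x)\le E_x\big[w(t-\tau,X_\tau);\ \tau<T_D\big],
\end{equation}
where $X$ sees the environment backwards from time $t$ and $\tau\le T_A$ is a bounded stopping time.

\begin{proposition}\label{prop:KO}
If $R\ge1$ and $B(z,R)\cap A=\emptyset$, then
\begin{equation}\label{eq:KO}
\Big\|\sup_{[-R^2,0]\times B(z,R/2)}|w|\,\Big\|_{L^2(\P)}\le CR^{-\alpha}\exp\{-c(aR^\alpha)^{1/8}\}.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:limit}
Suppose that two plain models have domains containing $B(z,R)$ and the same potentials on the edges meeting $B(z,R)$. Then the difference $w$ of their dynamics satisfies \eqref{eq:KO} with $a=0$, and for $r\ge1$ their marginals on $B(z,r)$ are within total variation distance $C(r/R)^\alpha$.

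In particular, the dynamics of $\P_U$ converges as $U\uparrow\Z^d$ to a process $\phi^*$ with one-time law $\P^V$. This process is stationary and ergodic in space and time, and invariant in law under the lattice symmetries.
\end{proposition}

Both results follow from one deterministic lemma. Let $\beta=\alpha+\frac14$, and note that $\beta<2$ because $d\le5$. For functions $w,\Xi$ on $Z(0,R)$, let $M$ be the smallest number such that
\begin{equation}\label{eq:M}
|w|\le M\ \text{ on }Z(0,R),\qquad |\langle\Xi(t,\cdot)\rangle_Q|\le Mr^{-\beta},
\end{equation}
the latter for all dyadic cubes $Q\subset B_R$ of side $r\ge1$ and all $t\in r^2\Z\cap[-R^2,0]$.

\begin{lemma}\label{lem:det}
Assume that one of the following holds in $Z(0,R)$:
\begin{enumerate}[label=(\alph*)]
\item $\partial_tw=\cL_tw$ and $\Xi=w$;
\item $w\ge0$, $w=0$ on a set $D\subset\Z^d$, $\partial_tw\le\cL_tw$ off $D$, and $\Xi=w-\rho+a$, where $a\ge0$ and $\rho\ge0$ is independent of time and supported on $D$.
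\end{enumerate}
Then $|w|\le CMR^{-\beta}$ on $Z(0,R/2)$.
\end{lemma}

\begin{proof}
Let $\delta(t,x)=R-\max(|x|,\sqrt{|t|})$, and let $(t_0,x_0)$ maximize $\delta^\beta|w|$ on $Z(0,R)$. Put $s=|w(t_0,x_0)|$ and $\delta_0=\delta(t_0,x_0)$. We must show that $s\delta_0^\beta\le CM$, and may assume $s>0$. Let $c_1\in(0,\frac14)$ be a constant fixed below, and let $\ell$ be the smallest power of two with $M\ell^{-\beta}\le c_1s$. As $s\le M$ we have $\ell\ge2$, and $s\ell^\beta\le CM$ by minimality.

It thus suffices to derive a contradiction from $\delta_0>j^2\ell$, where $j$ is a large constant. Under this assumption, the choice of $(t_0,x_0)$ gives
\begin{equation}\label{eq:flat}
|w|\le(1-1/j)^{-\beta}s\le2s\quad\text{on }[t_0-j^2\ell^2,0]\times B(x_0,j\ell).
\end{equation}

In case (a), \eqref{eq:holder} shows that $w$ is within $s/2$ of $w(t_0,x_0)$ on $[t_0-\ell^2,t_0]\times B(x_0,\ell)$. This contradicts \eqref{eq:M} for the dyadic cube of side $\ell$ containing $x_0$.

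In case (b), pick $t_1\in\ell^2\Z$ with $\ell^2\le t_0-t_1\le2\ell^2$. By \eqref{eq:FK}, \eqref{eq:hk}, \eqref{eq:exit} and \eqref{eq:flat}, there is a constant $C_1$, independent of $j$, such that
\[
s\le C\ell^{-d}\sum_{y\in B(x_0,C_1\ell)}w(t_1,y)+s/2 .
\]
Hence $\langle w(t_1,\cdot)\rangle_Q\ge2c_1s$ for some dyadic cube $Q\subset B(x_0,(C_1+1)\ell)$ of side $\ell$; this fixes $c_1$. We now use \eqref{eq:M} at time $t_1$ for $Q$, and at time $0$ for its dyadic subcubes $Q'$ of side $r$. With $u=s+a$ we get
\begin{equation}\label{eq:frost}
\langle\rho\rangle_Q\ge c_1u,\qquad\langle\rho\rangle_{Q'}\le3u(\ell/r)^\beta .
\end{equation}
Since $\beta<2$, a sum over dyadic $r$ gives, for all $x\in Q$,
\[
\sum_{y\in Q}G(x,y)\rho(y)\le Cu\sum_{r\le\ell}r^2(\ell/r)^\beta\le Cu\ell^2 .
\]
The measure $\rho1_Q$ has mass at least $c_1u\ell^d$ and is supported on $D$. Therefore \eqref{eq:frost} implies
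\begin{equation}\label{eq:capQ}
\capa(D\cap Q)\ge c\ell^{d-2}.
\end{equation}
By \eqref{eq:hit}, with probability at least $c$ the walk from $x_0$ enters $D$ before time $C\ell^2$ and before leaving $B(x_0,C\ell)$. These constants do not depend on $j$. Now \eqref{eq:FK} and \eqref{eq:flat} give $s\le(1-c)(1-1/j)^{-\beta}s$, which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Propositions~\ref{prop:KO} and~\ref{prop:limit}]
Take $z=0$. The two propositions correspond to cases (b) and (a). In both, the averages of $\Xi$ obey \eqref{eq:avg} up to constants. Also $|w|\le|\Xi|$ pointwise, since $w$ and $\rho$ have disjoint supports. Using $\partial_t|w(t,x)|\le\Lambda\sum_{y\sim x}|w(t,y)|$, we get
\[
\sup_{t\in[n,n+1]}|w(t,x)|\le|\Xi(n,x)|+\Lambda\sum_{y\sim x}\int_n^{n+1}|\Xi(t,y)|\,dt ,
\]
which has Gaussian tails by Jensen's inequality. We count these suprema among the conditions at scale $r=1$ in \eqref{eq:M}. The probability that some condition at scale $r$ fails with $uR^{1/4}$ in place of $M$ is then at most
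\begin{equation}\label{eq:union}
C(R/r)^{d+2}\exp\{-cu^2(R/r)^{1/2}\}.
\end{equation}
Summing over dyadic $r$ gives $\P(M>uR^{1/4})\le Ce^{-cu^2}$. By Lemma~\ref{lem:det}, the variable $R^\alpha\sup_{Z(0,R/2)}|w|$ has Gaussian tails.

Next suppose that $m=aR^\alpha$ is large. The event $\{M>\sqrt mR^{1/4}\}$ has probability at most $Ce^{-cm}$, so we may work on its complement. There $w\le a$ on $Z(0,R/2)$. Let $\ell\ge1$ be the smallest power of two with $\sqrt mR^{1/4}\ell^{-\beta}\le a/2$. As $\beta<2$ and $m\le R^\alpha$, we have $\ell\le CRm^{-1/4}$. By \eqref{eq:M}, every dyadic cube $Q\subset B_{R/2}$ of side $\ell$ satisfies \eqref{eq:frost} with $u=a$, and hence \eqref{eq:capQ}.

Start the walk from a point of $Z(0,R/4)$. By \eqref{eq:hit} it avoids $D$ for time $R\ell$ while staying in $B_{R/3}$ with probability at most $Ce^{-cR/\ell}$. By \eqref{eq:exit} it leaves $B_{R/3}$ earlier with probability at most $Ce^{-c\sqrt{R/\ell}}$. So \eqref{eq:FK} gives $w\le Ca\exp\{-cm^{1/8}\}$ on $Z(0,R/4)$.

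This proves \eqref{eq:KO} with the supremum taken over $Z(0,R/4)$. The stated form follows by stationarity in time and a covering by boundedly many smaller cylinders. The total variation bound in Proposition~\ref{prop:limit} follows from Lemma~\ref{lem:compare}. Finally, the dynamics of $\P_U$ is Cauchy as $U\uparrow\Z^d$, locally uniformly in $L^2$. Its limit is an equivariant function of the increments of $W$, which gives ergodicity and symmetry.
\end{proof}

\section{Critical exponents}\label{sec:exp}

This section proves Theorem~\ref{thm:exp}. Apply Lemma~\ref{lem:reflect}(i) to $\phi-a$ under $\P_U$, use the symmetry $\phi\mapsto-\phi$, and let $U\uparrow\Z^d$. This gives
\begin{equation}\label{eq:sym}
\P(\cC^a=K_0)=\P(\cC^{-a}=K_0)\quad\text{for all finite }K_0\neq\emptyset .
\end{equation}
We may therefore take $a\in[0,1]$ when proving \eqref{eq:arm} and \eqref{eq:mom}.

\begin{proof}[Proof of the upper bound in \eqref{eq:arm} and of \eqref{eq:beta}]
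Apply Section~\ref{sec:max} to $\P_U$ with $U\supset B_{R+1}$ and $A=B_R^c$. Let $E=\{\cC^a\not\subset B_R\}$. On the event that the cluster of the origin misses $A$, its sign is uniform. So for $q\in\{1,3\}$,
\[
\E_U[\psi_0^q;E]=\E_U[\psi_0^q;\,0\notin K]=\tfrac12\E\big[\psi^+(0,0)^q-\psi^-(0,0)^q\big]\le C\|w(0,0)\|_{L^2},
\]
by Cauchy--Schwarz and \eqref{eq:avg}. Proposition~\ref{prop:KO} yields
\begin{equation}\label{eq:warm}
\E_U[\psi_0^q;E]\le CR^{-\alpha}\exp\{-c(aR^\alpha)^{1/8}\},\qquad q\in\{1,3\}.
\end{equation}
By FKG, $\E_U[\psi_0;E]\ge\P_U(\phi_0>2)\P_U(E)$. Lemma~\ref{lem:shift} with $g=2\cdot1_{\{0\}}$ shows that $\P_U(\phi_0>2)\ge c$. Letting $U\uparrow\Z^d$ gives the upper bound in \eqref{eq:arm}, even without the restriction $|\cC^a|<\infty$.

In particular, all clusters of $\phi$ are finite. Connection events are approximated by local events uniformly in $U$, so Lemma~\ref{lem:reflect}(i), the FKG inequality and \eqref{eq:warm} pass to $\P$. For $a<0$, summing \eqref{eq:sym} over $K_0$ gives
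\[
\P(|\cC^a|=\infty)=\P(\phi_0>a)-\P(\phi_0>|a|)=\P(|\phi_0|<|a|).
\]
The conditional density of $\phi_0$ given its neighbours is bounded above. It is bounded below on $[-1,1]$ when the neighbours lie in a fixed bounded interval. This proves \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of the two-point estimate in \eqref{eq:vol}]
Let $f$ be $\tanh$ or the identity. The Helffer--Sj\"ostrand formula \cite{NS,GOS} reads
\[
\E_U[f(\phi_x)f(\phi_y)]=\int_0^\infty\E\big[f'(\phi(0,x))\,P_x(X_t=y,\,t<T_{U^c})\,f'(\phi(t,y))\big]\,dt ,
\]
with the environment $\omega_t=V''(\nabla\phi(t,\cdot))$. By Jensen's inequality, the product of the two factors $f'$ has mean at least $c$. So \eqref{eq:hk} and \eqref{eq:exit} give, in the limit $U\uparrow\Z^d$,
\begin{equation}\label{eq:cov}
\E[f(\phi_x)f(\phi_y)]\asymp|x-y|^{2-d},\qquad x\neq y .
\end{equation}
By Lemma~\ref{lem:reflect}(i), $\E[f(\phi_0)f(\phi_x)]=2\E[f(\phi_0)f(\phi_x);x\in\cC^0]$. For $f=\tanh$ this is at most $2\P(x\in\cC^0)$, and at least $c\P(x\in\cC^0)$ by FKG.
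\end{proof}

\begin{proof}[Proof of the remaining lower bounds]
Let $R$ be a positive integer and $B'=B(5Re_1,R)$. For a cluster $\sC$ of $\phi$ set
\[
\sm(\sC)=R^{-d_f}\sum_{\sC\cap B_R}|\phi|,\qquad \sm'(\sC)=R^{-d_f}\sum_{\sC\cap B'}|\phi|,\qquad \sm_3(\sC)=R^{-d_f}\sum_{\sC\cap B_R}|\phi|^3 .
\]
By Lemma~\ref{lem:reflect}(i), $\sum_\sC\sm(\sC)^2$ is a conditional expectation of $(R^{-d_f}\sum_{B_R}\phi)^2$. So by \eqref{eq:avg},
\begin{equation}\label{eq:sq}
\E\Big[\Big(\sum_\sC\sm(\sC)^2\Big)^p\Big]\le C(p),\qquad p\ge1 .
\end{equation}
In the same way, \eqref{eq:cov} gives $\E\sum\sm\sm'\ge c$. By the Paley--Zygmund inequality, $\sum\sm\sm'\ge c$ with probability at least $c$.

By \eqref{eq:warm}, the sum of $\sm'+\sm_3$ over the clusters meeting both boxes has mean at most $C$. The sum of $\sm$ over the clusters not contained in $B_{LR}$ has mean at most $CL^{-\alpha}$. Take for $L$ a large constant. Then, with probability at least $c$, some positive cluster $\sC\subset B_{LR}$ meets both boxes and satisfies $\sm(\sC)\ge c$ and $\sm_3(\sC)\le C$. By H\"older's inequality, $|\sC\cap B_R|\ge cR^{d_f}$.

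This event depends only on $B_{LR+1}$. Choose a finitely supported $g$ equal to $a$ on this box, with $\|g\|^2\le Ca^2R^{d-2}$. By Lemma~\ref{lem:shift}, the field $\phi-a$ has such a cluster with probability at least $c\exp\{-Ca^2R^{d-2}\}$. Counting the vertices of $\sC\cap B_R$ and using translation invariance, we find
\[
\P\big(\cC^a\not\subset B_R,\ cR^{d_f}\le|\cC^a|<\infty\big)\ge cR^{-\alpha}e^{-C(R/\xi)^{d-2}} .
\]
This is the lower bound in \eqref{eq:arm}. Taking $R$ of order $n^{1/d_f}$, or of order $\xi$, gives the lower bounds on the volume in \eqref{eq:vol} and \eqref{eq:mom}.
\end{proof}

\begin{proof}[Proof of the remaining upper bounds]
By FKG, the probability that $x_0,\dots,x_k$ lie in one positive cluster is at most $C(k)$ times the expectation of $\prod_i|\phi_{x_i}|$ on this event. Summing over $x_i\in B_{2R}$ and using \eqref{eq:sq} and translation invariance, we get
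\[
\E|\cC^0\cap B_R|^k\le C(k)R^{(k+1)d_f-d}=C(k)R^{kd_f-\alpha}.
\]
Hence $\P(|\cC^0|\ge n)\le\theta(0,R)+CR^{d_f-\alpha}/n$, and $R=n^{1/d_f}$ completes \eqref{eq:vol}. For $a>0$ we have $\cC^a\subset\cC^0$, so by Cauchy--Schwarz
\[
\E|\cC^a|^k\le\E|\cC^0\cap B_\xi|^k+\sum_{R\in\{\xi,2\xi,4\xi,\dots\}}\big(\E|\cC^0\cap B_{2R}|^{2k}\,\theta(a,R)\big)^{1/2}\le C(k)\,\xi^{kd_f-\alpha}.\qedhere
\]
\end{proof}

\section{Crossing and capacity estimates}\label{sec:cross}

Theorem~\ref{thm:exp} does not exclude macroscopic clusters of very small volume. In this section we control all crossing clusters, uniformly over models. We say that a cluster \emph{crosses $(z,r)$} if it meets both $B(z,r)$ and $B(z,2r)^c$. The existence of such a cluster with a given sign depends only on the configuration in $B(z,2r+1)\setminus B(z,r-1)$.

\begin{proposition}\label{prop:rsw}
Consider an even model, $r\ge C$ and $a\in[0,1]$. If $a>0$, assume that the model is plain and that $U\supset B(z,2r)$. Then
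\[
\P\big(\text{no positive cluster of $\phi-a$ crosses }(z,r)\big)\ge\exp\big\{-Ce^{-c(ar^\alpha)^{1/8}}\big\}.
\]
\end{proposition}

\begin{proof}
Apply Section~\ref{sec:max} with $A=A_1\cup A_2$, where $A_1=B(z,r)$ and $A_2=B(z,2r)^c$. Let $\mathcal Z_{\pm\pm}$ be the partition functions obtained from $\mu_+$ by multiplying the boundary values on $A_1$ and $A_2$ by the indicated signs. Flipping the clusters that meet $A_2$ shows that
\[
\P(\text{no positive crossing}\mid\cF)=\mathcal Z_{+-}/\mathcal Z_{++}.
\]
In the Gaussian case this ratio is explicit \cite{LW}. Here we bound it from below.

Let $S=\{x:|x-z|=\lfloor3r/2\rfloor\}$, and let $u$ denote the free variables on $S$. Integrating out the two sides of $S$ separately, we can write $\mathcal Z_{\pm\pm}=\int I_1(\pm u)I_2(\pm u)\,du$, because all potentials are even. By Cauchy--Schwarz,
\[
\Aff(\mu_+|_S,\mu_-|_S)=\frac1{\mathcal Z_{++}}\int\sqrt{I_1(u)I_2(-u)}\,\sqrt{I_1(-u)I_2(u)}\,du\le\frac{\mathcal Z_{+-}}{\mathcal Z_{++}} .
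\]
By Lemma~\ref{lem:compare} at radius $2r$, the left-hand side is at least $\exp\{-C\E[m^2\mid\cF]\}$. The set $S^+$ is at distance at least $r/4$ from $A$. So Proposition~\ref{prop:KO} and a covering give $\E m^2\le C\exp\{-c(ar^\alpha)^{1/8}\}$. Jensen's inequality concludes the proof.
\end{proof}

In the next lemma it is important that $w$ does not depend on the box $B(z,r)$.

\begin{lemma}\label{lem:box}
In the setting of Section~\ref{sec:max} with $a=0$, let $r\ge C$ and $B(z,8r)\cap A=\emptyset$. Then
\[
\P\big(\text{a positive cluster meets $A$ and }B(z,r)\mid\cF\big)\le Cr^\alpha\,\E\big[\textstyle\sup_{Z(z,4r)}w\mid\cF\big].
\]
\end{lemma}

\begin{proof}
Let $E$ be the event in question, and let $\cG$ be the event that no negative cluster crosses $(z,r)$. Both are increasing. Lowering the boundary values of $\mu_+$ to zero gives an even model, so $\mu_+(\cG)\ge c$ by Proposition~\ref{prop:rsw} and symmetry.

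Flipping all clusters that meet $A$ maps $\mu_+$ to $\mu_-$. It keeps all negative clusters, and on $E$ it creates a negative crossing. Hence, by FKG,
\[
\mu_+(\cG)-\mu_-(\cG)\ge\mu_+(\cG\cap E)\ge c\,\mu_+(E).
\]
Now bound the left-hand side by Lemma~\ref{lem:compare} with $S=B(z,3r)$.
\end{proof}

Together with Proposition~\ref{prop:KO}, this shows that in every even model, for $1\le r\le R$,
\begin{equation}\label{eq:cross}
\P\big(\text{a cluster meets $B_r$ and }B_R^c\big)\le C(r/R)^\alpha .
\end{equation}

We next show that a crossing cluster has large capacity at most scales. Fix a plain model and $z\in\Z^d$. Let $r_k=100^k$ and $\A_k=B(z,8r_k)\setminus B(z,r_k/8)$, and let $\cI$ be a finite non-empty set of indices with $B(z,9r_k)\subset U$ for $k\in\cI$. Write $\overline D$ for a set $D$ together with its neighbours.

A random union of clusters $D$ is \emph{local} if each event $\{D=D_0\}$ is determined by $\zeta$, the values of $\phi$ on $\overline{D_0}$, and the values of $\phi$ outside $\bigcup_{k\in\cI}\A_k$. It is \emph{$\eta$-thin at $k$} if one of its clusters crosses $(z,r_k)$ and yet $\capa(D\cap\A_k)\le\eta r_k^{d-2}$.

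\begin{proposition}\label{prop:fat}
There is a function $q$, depending only on $d$ and $\Lambda$, with $q(\eta)\to0$ as $\eta\to0$, such that the following holds. If $D$ is local, $\eta\in(0,1)$ and $r_k\ge C(\eta)$ for all $k\in\cI$, then
\[
\P(D\text{ is $\eta$-thin at every }k\in\cI)\le q(\eta)^{|\cI|}.
\]
\end{proposition}

Let $\chi_k:\Z^d\to[0,1]$ equal one for $r_k/2\le|x-z|\le3r_k$, vanish unless $r_k/4<|x-z|<4r_k$, and satisfy $|\nabla\chi_k|\le C/r_k$. We will use Hardy's inequality $\sum_x(1+|x-z|)^{-2}g(x)^2\le C\sum_e(\nabla_eg)^2$, valid for $g$ vanishing at infinity. We first decouple the scales.

\begin{lemma}\label{lem:dec}
For $k\in\cI$, let $E_k$ depend only on $(\phi,\zeta)$ in $\{\chi_k=1\}$ and satisfy $\P(E_k)\le\delta$. Then $\P(\bigcap_kE_k)\le C(2\delta)^{c|\cI|}$.
\end{lemma}

\begin{proof}
Let $p_k(\phi)$ be the conditional probability of $E_k$ given $\phi$ off $\A_k$. By the Markov property, $\P(\bigcap E_k)=\E\prod p_k$. Apply Lemma~\ref{lem:shift} in each $\A_k$ with $g=(1-\chi_k)(\phi'-\phi)$, and sum the norms using Hardy's inequality. For any two configurations this gives
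\[
\prod_kp_k(\phi)^2\le e^{C\|\phi-\phi'\|^2}\prod_kp_k(\phi').
\]
The set $\cG=\{\sum_kp_k\le2\delta|\cI|\}$ has probability at least $\frac12$, and $\prod p_k\le(2\delta)^{|\cI|}$ on it. Hence $\prod p_k^2\le(2\delta)^{|\cI|}\exp\{C\operatorname{dist}(\phi,\cG)^2\}$. Since $\prod p_k\le1$, we may raise the right-hand side to any small power. The claim follows because $\E\exp\{c\operatorname{dist}(\phi,\cG)^2\}\le C$ by \eqref{eq:conc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fat}]
The idea, familiar from \cite{DPR1}, is that shifting the field on a set of small capacity is cheap. At the price of a factor $2^{|\cI|}$, we prescribe for each $k$ the sign $\iota_k$ of a crossing cluster in $D$. Call the resulting event $E$, and let $E(D_0)=E\cap\{D=D_0\}$. We view these as sets of fields, with $\zeta$ implicit.

Let $h_k$ be the equilibrium potential of $\overline{D_0\cap\A_k}$, and put
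\[
g=\eta^{-1/2}\sum_{k\in\cI}\iota_kr_k^{-\alpha}\chi_k,\qquad g_0=\eta^{-1/2}\sum_{k\in\cI}\iota_kr_k^{-\alpha}\chi_kh_k .
\]
If $E(D_0)\neq\emptyset$, Hardy's inequality gives $\|\chi_kh_k\|^2\le C\capa(D_0\cap\A_k)\le C\eta r_k^{d-2}$. So $\|g_0\|^2\le C|\cI|$. From $H(\phi+g_0)+H(\phi-g_0)\le2H(\phi)+\Lambda\|g_0\|^2$ and Cauchy--Schwarz we obtain
\[
\P(E(D_0))\le e^{C|\cI|}\,\P\big(\phi-g_0\in E(D_0)\big)^{1/2}\,\P\big(\phi+g_0\in E(D_0)\big)^{1/2}.
\]
The functions $g_0$ and $g$ agree on $\overline{D_0}$ and off the annuli. By locality we may replace $g_0$ by $g$, which does not depend on $D_0$. Summing over $D_0$ and using Cauchy--Schwarz again,
\[
\P(E)\le e^{C|\cI|}\,\P(\phi-g\in E)^{1/2}.
\]
If $\phi-g\in E$, then for each $k$ the field $\phi-\iota_k\eta^{-1/2}r_k^{-\alpha}$ has a cluster of sign $\iota_k$ crossing $(z,r_k)$. By Proposition~\ref{prop:rsw} and symmetry, each of these events has probability at most $C\exp\{-c\eta^{-1/16}\}$. Lemma~\ref{lem:dec} completes the proof.
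\end{proof}

\section{Three arms}\label{sec:three}

Consider a plain model whose domain contains $B_R$. Let $R=Lr$, and let $\Gamma\subset B_{R/4}$ be a set of points at mutual distance at least $r/4$. For $z\in\Gamma$, let $n_z$ be the number of clusters meeting both $B(z,r)$ and $A=B_R^c$.

\begin{theorem}\label{thm:three}
If $L\ge C$ and $r\ge C(L)$, then $\displaystyle\sum_{z\in\Gamma}\P(n_z\ge3)\le CL^{-c}$.
\end{theorem}

We first count the boxes met by two clusters. For the Gaussian field, sharp two-arm estimates are proved in \cite{CD3}.

\begin{lemma}\label{lem:two}
If $\gamma\in(0,\frac12)$, $L\ge C(\gamma)$ and $r\ge C(L)$, then $\sum_{z\in\Gamma}\P(n_z\ge2)\le CL^{\alpha+(2d+1)\gamma}$.
\end{lemma}

\begin{proof}
Let $K$ and $w$ be as in Section~\ref{sec:max}, with $a=0$. Call $z\in\Gamma$ \emph{fat} if $\capa(K\cap B(z,2r))\ge L^{-d\gamma}r^{d-2}$.

Cover $B(z,r)$ by at most $CL^{d\gamma}$ boxes $B(z',rL^{-\gamma})$ with $z'\in B(z,r)$. Suppose that $K$ meets one of them and that $z$ is not fat. Then $K$ is $L^{-2\gamma}$-thin around $z'$ at all $k$ with $rL^{-\gamma}\le r_k\le r/10$. There are at least $c\gamma\log L$ such indices, and $K$ is local. By Proposition~\ref{prop:fat}, the probability that $K$ meets $B(z,r)$ while $z$ is not fat is at most $L^{-d}$.

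Given $n_z\ge2$, both signs occur among these $n_z$ clusters with probability at least $\frac12$. As $|\Gamma|\le CL^d$, Lemma~\ref{lem:box} gives
\begin{equation}\label{eq:two}
\sum_{z\in\Gamma}\P(n_z\ge2)\le C+Cr^\alpha\,\E\Sigma(0),\qquad \Sigma(t)=\sum_{z\text{ fat}}\ \sup_{(t',x)\in Z(z,4r)}w(t+t',x).
\end{equation}
Since $\Sigma$ is stationary, it suffices to bound its average over $t\in[-t_*/2,0]$, where $t_*=R^2L^{-\gamma}$.

Let $\overline w$ be the supremum of $w$ on $[-R^2,0]\times B_{R/2}$. Let $u(t,x)$ be the probability that the walk from $x$, run backwards from time $t$ to time $-t_*$, avoids $K$. By \eqref{eq:FK} and \eqref{eq:exit}, we have $w\le\overline w\,(u+C\exp\{-cL^{\gamma/2}\})$ on $[-t_*,0]\times B_{R/3}$. By \eqref{eq:hk} and the Markov property,
\[
\sup_{(t',x)\in Z(z,4r)}u(t+t',x)\le Cr^{-d}\sum_ye^{-c|y-z|/r}\,u(t-17r^2,y).
\]
Let $Y$ be the set of vertices within distance $rL^\gamma$ of a fat point. Summing over fat $z$ gives
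\begin{equation}\label{eq:Sigma}
\Sigma(t)\le C\overline w\,\Big(1+r^{-d}\sum_{y\in Y}u(t-17r^2,y)\Big).
\end{equation}

We now reverse time. For the walk run forwards from time $-t_*$,
\[
\int_{-t_*}^0\sum_{y\in Y}u(t,y)\,dt=\sum_{x\in\Z^d}E_x\Big[\int_0^{t_*\wedge T_K}1_Y(X_s)\,ds\Big].
\]
By \eqref{eq:exit}, $\sum_xP_x(T_Y\le t_*)\le CR^d$. By \eqref{eq:hit}, a walk located in $Y$ enters $K$ within time $Cr^2L^{2\gamma}$ with probability at least $cL^{-(2d-2)\gamma}$. Its expected time in $Y$ before $T_K$ is therefore at most $Cr^2L^{2d\gamma}$. So the last display is at most $CR^dr^2L^{2d\gamma}$.

By \eqref{eq:Sigma}, the time average of $\Sigma$ is at most $C\overline w\,L^{d-2+(2d+1)\gamma}$. Proposition~\ref{prop:KO} gives $\E\overline w\le CR^{-\alpha}$, and the lemma follows from \eqref{eq:two}.
\end{proof}

A third cluster costs a factor $L^{-\alpha}$, which only just compensates the count in Lemma~\ref{lem:two}. The gain comes from the fact that it also has to avoid the first two.

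\begin{proof}[Proof of Theorem~\ref{thm:three}]
Fix $z\in\Gamma$. Reveal the clusters of the vertices of $B(z,r)$ one at a time in a fixed order, and stop once two clusters meeting $A$ have been found or no vertex is left. Let $D$ be the union of the revealed clusters. It is local. By Lemma~\ref{lem:reflect}(ii), the remaining field follows an even model on $U\setminus D$, given a $\sigma$-algebra $\cF_D$ which contains $\{n_z\ge2\}$.

There are at least $c\log L$ indices $k$ with $40r\le r_k\le R/100$. Apply Proposition~\ref{prop:fat} to each subset containing at least half of them. If $\eta$ is a small enough constant, then outside an event of probability $L^{-2d}$, the event $\{n_z\ge2\}$ implies
\begin{equation}\label{eq:good}
\capa(D\cap\A_k)\ge\eta r_k^{d-2}\quad\text{for at least half of these }k .
\end{equation}
For such $k$, \eqref{eq:hit} shows that a walk started in $B(z,r_k)$ enters $D$ with probability at least $c$ before time $Cr_k^2$ and before leaving $B(z,Cr_k)$. Keep $c\log L$ of these indices, with large constant gaps between them and below the top scale, and make one attempt for each in increasing order. We find that, in every environment, a walk from $B(z,4r)$ enters $D$ before time $R^2/2$ and before leaving $B(z,R/4-1)$, except with probability $CL^{-c_2}$.

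Now apply Section~\ref{sec:max} to the even model on $U\setminus D$, with the set $A$ and $a=0$. The resulting function $w$ vanishes on $D$. So on \eqref{eq:good}, the bound \eqref{eq:FK} gives
\[
\sup_{Z(z,4r)}w\le CL^{-c_2}\sup_{[-R^2,0]\times B_{R/2}}w .
\]
Lemma~\ref{lem:box}, Proposition~\ref{prop:KO} and sign symmetry then yield $\P(n_z\ge3\mid\cF_D)\le CL^{-\alpha-c_2}$. Hence
\[
\P(n_z\ge3)\le L^{-2d}+CL^{-\alpha-c_2}\,\P(n_z\ge2).
\]
Sum over $z$ and apply Lemma~\ref{lem:two} with $(2d+1)\gamma\le c_2/2$.
\end{proof}

\section{Exchanging the potentials}\label{sec:swap}

We now prove Theorem~\ref{thm:univ}. Fix a potential $V$, and let $\sigma=\sigma(V)>0$ be its effective stiffness, defined in \eqref{eq:sigma} below. We enlarge $\Lambda$ if necessary so that $\sigma t^2/2$ is a potential. The law of the clusters for this quadratic potential does not depend on $\sigma$, as one sees by rescaling the field.

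Let $L\ge2$ be an integer and $O\subset\R^d$ a finite union of cubes. The \emph{hybrid} $\P_N^O$ is the plain model on $B_{LN}$ with $V_e=V$ if the midpoint of $e$ lies in $NO$, and $V_e(t)=\sigma t^2/2$ otherwise. Let $\phi_N^O$ be its dynamics. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:hom}
For fixed $L,O$ and any sequence of cubes $Q_N\subset B_{LN}$,
\[
N^{-d_f}\sum_{x\in Q_N}\big(\phi_N^O(0,x)-\phi_N^\emptyset(0,x)\big)\longrightarrow0\quad\text{in }L^2(\P).
\]
\end{lemma}

We upgrade this to a statement about the microscopic field. To a cube $Q\subset[-L/2,L/2]^d$ of side $s<\frac1{10}$ we attach the integer part $z$ of $N$ times its centre, the radius $r=\lfloor3sN\rfloor$, and the \emph{exterior} $\{x:|x-z|\ge r\}$.

\begin{proposition}\label{prop:cloak}
Fix $L,O,Q$. The total variation distance between the laws of the field and bonds in the exterior of $Q$, under $\P_N^O$ and under $\P_N^{O\cup Q}$, tends to zero as $N\to\infty$.
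\end{proposition}

\begin{proof}
By the Markov property it suffices to compare the fields on $S=\{x:|x-z|=r\}$. Let $w$ be the difference of the two dynamics and let $R=r/2$. For $z'\in S^+$, the two models have the same potentials near $B(z',R)$, so case (a) of Lemma~\ref{lem:det} applies around $z'$. By Lemma~\ref{lem:compare} and a covering, it is enough to show that $R^{-1/4}\E M\to0$, uniformly in $z'$.

Fix $\eta>0$. By \eqref{eq:union}, the conditions in \eqref{eq:M} at scales below $\eta R$ contribute at most $C\eta^{1/8}$ to $R^{-1/4}\E M$. There are at most $C(\eta)$ other conditions. The contribution of each tends to zero by Lemma~\ref{lem:hom} and stationarity. Now let $\eta\to0$.
\end{proof}

We come to the cancellation described in the introduction. Fix a partition of $\Z^d$ into cells. The \emph{trace} of a cluster is the set of cells that it meets. Let $\sT$ be the multiset of all traces containing at least two cells. Suppose that $B(z,r)$ lies in a single cell $\Delta$, and let $n$ be the number of clusters meeting both $B(z,r)$ and $\Delta^c$.

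\begin{lemma}\label{lem:cancel}
For every $[0,1]$-valued function $F$ of $\sT$, there is a $[-1,2]$-valued function $\widehat F$ of the signs and bonds in $\{x:|x-z|\ge r\}$ such that, in every even model,
\[
|\E F-\E\widehat F|\le2\,\P(n\ge3).
\]
\end{lemma}

\begin{proof}
Consider the components of the bond graph restricted to $\{x:|x-z|\ge r\}$. Call such a component an \emph{arm} if it meets both $B(z,r)$ and $\Delta^c$. The full configuration induces a partition $\pi$ of the arms into $n$ blocks, one for each cluster. The trace of such a cluster is the union of the traces of its arms, since the rest of it lies in $\Delta$. All other clusters contributing to $\sT$ avoid $B(z,r)$. So, given the exterior configuration, $F$ is a function $F(\pi)$, and the same rule defines $F$ on every partition of the arms.

Let $\pi_1$ be the partition with a single block, and let $\pi_\pm$ be the partition of the arms according to their signs. Set
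\[
\widehat F=2F(\pi_\pm)-F(\pi_1).
\]
If $n\le1$, the three partitions coincide and $\widehat F=F$. If $n=2$, then by Lemma~\ref{lem:reflect}(i), given the bonds, $\pi_\pm$ equals $\pi$ or $\pi_1$ with probability $\frac12$ each. The conditional mean of $\widehat F$ is then $F(\pi)$. In all cases $|F-\widehat F|\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $\delta=\epsilon/(2d+1)$. We will choose $L$ large, then $s$ small, then $N$ large. Cut $O_*=[-L/2,L/2)^d$ into cubes of side $s$, where $1/s$ is an integer.

Lemma~\ref{lem:cancel} does not cover cubes near the boundary of a cell, so we use several partitions. For $0\le j\le d$, let grid $j$ be the partition of $\R^d$ into cubes of side $\delta$ with corners in $\delta\Z^d+\frac{j\delta}{d+1}(1,\dots,1)$. Let $\sT_j$ be the multiset of traces for this grid dilated by $N$. Each coordinate of a point is closer than $\delta/(2d+2)$ to the walls of at most one grid. We can therefore assign to each small cube $Q$ an index $j$ such that its centre is at distance at least $\delta/(2d+2)$ from all walls of grid $j$. Let $\mathcal Q_j$ be the set of cubes with index $j$, and $O_j$ the union of the cubes with index less than $j$. Thus $O_0=\emptyset$ and $O_{d+1}=O_*$. We claim that
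\begin{equation}\label{eq:round}
\limsup_{N\to\infty}\TV\big(\P_N^{O_j}(\sT_j\in\cdot\,),\ \P_N^{O_{j+1}}(\sT_j\in\cdot\,)\big)\le C(\delta,L)\,s^c\log(1/s).
\end{equation}

For $Q\in\mathcal Q_j$, let $n_Q$ be the number $n$ of Lemma~\ref{lem:cancel} for grid $j$ and the box $B(z,r)$ attached to $Q$. Let $R=\delta N/(8d)$, and cover the centres $z$ by $C(\delta,L)$ boxes $B(z_0,R/4)$ with $B(z_0,R)\subset B_{LN}$. If $z\in B(z_0,R/4)$, then $B(z_0,R)$ lies in the cell of $z$. By Theorem~\ref{thm:three}, for small $s$, large $N$ and every $O$,
\begin{equation}\label{eq:tau}
\sum_{Q\in\mathcal Q_j}\P_N^O(n_Q\ge3)\le\tau:=C(\delta,L)\,s^c .
\end{equation}
Enumerate $\mathcal Q_j$ as $Q_1,\dots,Q_m$, and let $O^{(i)}=O_j\cup Q_1\cup\dots\cup Q_i$. By Lemma~\ref{lem:cancel} and Proposition~\ref{prop:cloak}, the distance in \eqref{eq:round} is at most
\[
2\sum_{i=1}^m\Big(\P_N^{O^{(i-1)}}(n_{Q_i}\ge3)+\P_N^{O^{(i)}}(n_{Q_i}\ge3)\Big)+o(1)
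\]
as $N\to\infty$. The measure changes with $i$, so we average over a uniformly random enumeration. Given $O^{(i)}$, the cube $Q_i$ is uniform among $i$ cubes. Given $O^{(i-1)}$, it is uniform among $m-i+1$ cubes. By \eqref{eq:tau} the average is at most $4\tau\sum_{i\le m}1/i+o(1)$. As $m\le(L/s)^d$, this proves \eqref{eq:round}.

If two configurations have the same $\sT_j$, then their clusters meeting at least two cells can be matched bijectively within Hausdorff distance $\delta N$. These include all clusters of diameter at least $\delta N$. Now glue optimal couplings for $j=0,\dots,d$ and compose the matchings. Diameters change by at most $2\delta N$ in each step. So for small $s$ and large $N$ we obtain a coupling of $\P_N^\emptyset$ and $\P_N^{O_*}$ under which, with probability at least $1-\epsilon/2$, all clusters of diameter at least $\epsilon N$ are matched within distance $\epsilon N$.

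It remains to pass to infinite volume. By Proposition~\ref{prop:limit}, the configurations in $B_{\sqrt LN}$ under $\P_N^{O_*}$ and $\P^V$ are within total variation distance $CL^{-\alpha/2}$. The same holds for $\P_N^\emptyset$ and the Gaussian field on $\Z^d$. By \eqref{eq:cross}, in either hybrid all clusters meeting $B_{2N/\epsilon}$ stay in $B_{\sqrt LN-1}$, except with probability $C(\epsilon\sqrt L)^{-\alpha}$. Choose $L$ so that these errors sum to less than $\epsilon/2$, and keep the matched pairs whose two members both meet $B_{2N/\epsilon}$. This is the required coupling.
\end{proof}

We end by indicating the limits of the method.

\begin{remark}
\begin{enumerate}[label=\arabic*)]
\item (Symmetry). The reflection symmetry fixes the critical level at zero and is the source of both \eqref{eq:heur} and Lemma~\ref{lem:cancel}. The excursion sets of the discrete free field and the vacant set of random interlacements have no such symmetry. The conjecture \cite{CDPR} that they belong to the same class is not settled here.
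\item (Other geometries). We have only treated $\Z^d$. It is natural to expect that the results of \cite{RZ} on slabs, including the plateau, hold for every potential. This would require a version of Lemma~\ref{lem:det} in which $r^{-\alpha}$ is replaced by the size of the fluctuations on the slab.
\end{enumerate}
\end{remark}

\appendix

\section{Homogenization of the hybrids}\label{app}

Let $\phi^*$ be as in Proposition~\ref{prop:limit}, and consider the stationary ergodic environment $\omega^*_t(e)=V''(\nabla_e\phi^*(-t,\cdot))$, with generator $\cL_t^*$. By \cite[Theorem 2.5]{ACDS} there is a random map $\Phi:\R\times\Z^d\to\R^d$, whose spatial gradient is a stationary, square integrable function of $\omega^*$, such that almost surely
\[
\partial_t\Phi+\cL^*_t\Phi=0,\qquad \lim_{n\to\infty}\ \frac1n\max_{[0,n^2]\times B_n}|\Phi(t,x)-x|=0 .
\]
These properties are preserved by averaging $\Phi$ over the lattice symmetries fixing the origin, so we may take $\Phi$ equivariant. The mean flux is then a multiple of the identity. We define $\sigma$ by
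\begin{equation}\label{eq:sigma}
\E\big[\omega_0^*(0,e_j)\big(\Phi^i(0,e_j)-\Phi^i(0,0)\big)\big]=\sigma1_{i=j}.
\end{equation}
We check that $\sigma>0$ at the end of the proof, which follows Tartar's method of oscillating test functions.

\begin{proof}[Proof of Lemma~\ref{lem:hom}]
Let $u^O$ solve $\partial_tu=\cL_tu$ in $B_{LN}$ for $t\ge0$, with zero boundary values, initial condition $1_{Q_N}$, and environment $\omega_t(e)=V_e''(\nabla_e\phi_N^O(-t,\cdot))$. Linearizing the dynamics shows that the derivative of $\sum_{Q_N}\phi^O_N(0,\cdot)$ with respect to the noise at $(-t,x)$ is $\sqrt2\,u^O(t,x)$. The variable in the lemma is centred by symmetry. By the Gaussian Poincar\'e inequality, its second moment is at most
\[
2N^{-d-2}\,\E\int_0^\infty\sum_x\big(u^O(t,x)-u^\emptyset(t,x)\big)^2dt .
\]

Rescale space by $N$ and time by $N^2$, and extend lattice functions as constants on the mesh cubes. Write $u_N$ for the rescaled $u^O$, $\nabla$ for the rescaled gradient, and $\Phi_N(t,x)=N^{-1}\Phi(N^2t,Nx)$. The energy identity and the Poincar\'e inequality give the deterministic bounds
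\begin{equation}\label{eq:energy}
\|u_N(t)\|_{L^2}\le C(L)e^{-c(L)t},\qquad\int_0^\infty\|\nabla u_N(t)\|_{L^2}^2\,dt\le C(L).
\end{equation}
We may argue along subsequences, and assume that $u_N(0)\to f$ in $L^2$. By dominated convergence, it then suffices to show that $u_N$ converges almost surely in $L^2(dt\,dx)$ to a limit which does not depend on $O$.

Let $O^\circ$ be the interior of $O\cap(-L,L)^d$. By Proposition~\ref{prop:limit}, $\phi_N^O-\phi^*\to0$ in $L^2(\P)$, uniformly over points whose rescalings lie in a compact subset of $O^\circ$. As $V''$ is bounded and continuous, along a subsequence we have almost surely that $\omega-\omega^*\to0$ locally in measure on $(0,\infty)\times O^\circ$. By the ergodic theorem, almost surely $\omega^*\nabla\Phi_N^i\rightharpoonup\sigma e_i$ weakly in $L^2_{\rm loc}$, and $|\nabla\Phi_N|^2$ is locally uniformly integrable. Also $\Phi_N\to x$ locally uniformly. Fix a realization with these properties.

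By \eqref{eq:energy}, the equation and the Aubin--Lions lemma, every subsequence has a further one along which $u_N\to u$ strongly in $L^2$, while $\nabla u_N\rightharpoonup\nabla u$ and $\omega\nabla u_N\rightharpoonup J$ weakly. Here $u\in L^2(H_0^1)$, $u(0)=f$ and $\partial_tu=\operatorname{div}J$. Off $O$ we have $\omega=\sigma$, so $J=\sigma\nabla u$ there.

Let $\chi$ be smooth and compactly supported in $(0,\infty)\times O^\circ$. Integrating the time derivative of $\int u_N\chi\Phi_N^i\,dx$ gives
\[
0=\iint u_N\Phi_N^i\,\partial_t\chi-\omega\nabla u_N\cdot\nabla(\chi\Phi_N^i)+\omega^*\nabla\Phi_N^i\cdot\nabla(\chi u_N).
\]
Expand the gradients by the discrete Leibniz rule, in which the undifferentiated factor is averaged over the two endpoints of the edge. The two terms without a derivative of $\chi$ combine into $\iint\chi(\omega^*-\omega)\nabla u_N\cdot\nabla\Phi_N^i$. This tends to zero by \eqref{eq:energy}, convergence in measure and uniform integrability. Each other term is the product of a strongly and a weakly convergent factor. In the limit,
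\[
0=\iint ux_i\,\partial_t\chi-x_iJ\cdot\nabla\chi+\sigma u\,\partial_i\chi .
\]
Testing $\partial_tu=\operatorname{div}J$ against $x_i\chi$ gives the same identity with $-\chi J_i$ as the last term. Hence $J=\sigma\nabla u$ almost everywhere, and $\partial_tu=\sigma\Delta u$.

When $O\supset[-2L,2L]^d$, the hybrid is defined without reference to $\sigma$, so the argument so far applies whatever its sign. Take $f=1$ and test the equation against the principal Dirichlet eigenfunction. The decay in \eqref{eq:energy} then forces $\sigma>0$. For every $O$, the limit $u$ is therefore the unique solution of the Dirichlet heat equation with initial condition $f$, which completes the proof.
\end{proof}

\end{document}
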